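\documentclass[11pt,leqno]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amssymb,amsmath}
\allowdisplaybreaks
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\textnormal{(\roman{enumi})}}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\av}[1]{\Big\langle #1\Big\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Cov}{Cov}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Hydrodynamic limit for Langevin dynamics]{Hydrodynamic limit and large deviations for Langevin dynamics in continuum}
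\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Hydrodynamic limit, large deviations, degenerate diffusions, interacting continuous particle systems, Lennard-Jones potential.}

\begin{abstract}
We prove that under diffusive scaling the particle density of the Langevin dynamics with a singular pair interaction, such as the Lennard-Jones potential, converges in dimension $d\le3$ to the solution of $\partial_t\rho=\Delta P(\rho)$, where $P$ is the thermodynamic pressure. Temperature, friction and density are arbitrary, and phase transitions are allowed. For the stationary process we also prove the large deviation upper bound predicted by macroscopic fluctuation theory, and the matching lower bound at every path which is bounded away from zero and infinity. The main step is to show that the microscopic stress cannot concentrate, although the noise acts on the velocities only. This is done by combining optimal transport with the mechanical instability of compressed chains of particles.
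\end{abstract}

\maketitle

\section{Introduction}

The Langevin equation
\begin{equation}\label{langevin}
dx_i=v_i\,dt,\qquad dv_i=-\sum_{j\ne i}\nabla\phi(x_i-x_j)\,dt-\kappa v_i\,dt+\sqrt{2\kappa/\beta}\,dB_i
\end{equation}
is the standard model for particles with pair potential $\phi$ in a heat bath of inverse temperature $\beta>0$. The bath acts through the friction $\kappa>0$ and independent Brownian motions $B_i$. We consider $N$ particles with periodized interaction on a $d$-dimensional torus of side $L$, where $N/L^d\to\bar\rho\in(0,\infty)$. Only mass is conserved, and one expects that on the length scale $L$ and the time scale $\kappa L^2$ the density obeys
\begin{equation}\label{pde}
\partial_t\rho=\Delta P(\rho),
\end{equation}
where $P$ is the equilibrium pressure. At a first order phase transition $P$ is constant on an interval, and \eqref{pde} becomes a Stefan problem.

Olla and Varadhan \cite{OV91} proved this for $d=1$ and regular repulsive potentials of finite range, following Varadhan's result \cite{Va91} for overdamped particles. Tremoulet \cite{Tr02} treated regular short range potentials in higher dimensions by the relative entropy method, which needs a smooth solution away from phase transitions and initial data close to local equilibrium. Equilibrium fluctuations for regular potentials are studied in \cite{OT03}. For overdamped particles in higher dimensions Uchiyama \cite{Uc00} derived \eqref{pde} conditionally on an a priori moment bound. Conrad and Grothaus \cite{CG11} constructed the infinite particle Langevin dynamics for singular potentials as a first step towards the hydrodynamics of realistic systems, their main example being the Lennard-Jones potential in $d=3$.

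To our knowledge, \eqref{pde} has not been derived from \eqref{langevin} for that example, nor for any potential in the presence of a phase transition. In this article we derive it for a class of singular potentials containing that example, at all temperatures and densities. We also determine the cost of deviations from \eqref{pde}. In units where $\beta=1$, and with $f$ the free energy density, macroscopic fluctuation theory \cite{BDG15} predicts that the stationary process follows a path $\rho$ with probability about $e^{-L^dI(\rho)}$, where
\begin{equation}\label{rate0}
I(\rho)=\int\big(f(\rho_0)-f(\bar\rho)\big)+\frac14\int_0^T\|\partial_t\rho-\Delta P(\rho)\|_{-1,\rho_t}^2\,dt
\end{equation}
and $\|\dv(\rho\nabla H)\|^2_{-1,\rho}=\int\rho|\nabla H|^2$. Non-rigorous derivations for particles in continuum can be found in \cite{SJA26} and, with inertia, in \cite{BG26}.

Our general scheme is that of \cite{GPV88} and \cite{KOV89}: the microscopic stress has to be replaced by the pressure of a local density. Two obstacles meet here. First, the stress is as large as the energy, so entropy bounds control it only in $L^1$. A vanishing fraction of the particles, arranged in strongly compressed chains, could carry a finite part of it. (For a related integrability problem on the lattice see \cite{GH26}.) Secondly, the generator is degenerate, so the entropy production contains no derivatives in the positions.

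We use only two consequences of the dynamics. On time average the velocities are almost Maxwellian given the positions, and the forces almost balance when tested against vector fields on the $N$-particle space. Three test fields then exclude concentration. The first is an optimal transport displacement and controls particles which are pressed from all directions. The second is a regularized Newton step for the energy. It shows that most strongly pressed particles are of this kind, since the others sit in unstable positions. This leaves about $L^{d-2}$ exceptional particles. For $d\le3$ they are too few to form a compressed chain across the torus, which the third field detects.

Testing a positive stress with a Brenier map is the idea of Serre's compensated integrability \cite{Se18}, and our regularization of that map is related to barycentric transport \cite{GJ20}. Identifying local limits as Gibbs measures and applying a virial theorem follows \cite{Va91,OVY93,Uc00}. The passage to macroscopic blocks imitates the effective flux argument for compressible fluids \cite{Li98}. The lower bound uses a feedback control built from the $H^{-1}$ distance, in the spirit of \cite{FK06}.

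The main results are the following.
\begin{itemize}
\item Uniform integrability of the stress under path measures whose energy and relative entropy are of order $N$. (Theorem \ref{thm:ui}.)
\item Replacement of the stress by the pressure, up to events of superexponentially small probability. (Theorem \ref{thm:repl}.)
\item Convergence of the density to the unique weak solution of \eqref{pde}, for all times and all initial laws which have a limiting profile and relative entropy $O(N)$. (Theorem \ref{thm:hydro}.)
\item The large deviation upper bound with rate \eqref{rate0}, and the matching lower bound at all paths bounded away from $0$ and $\infty$, with no smoothness assumption. (Theorem \ref{thm:ldp}.)
\end{itemize}
They hold for $d\le3$ under the conditions (R) and (D) of Section \ref{sub:cond}. Neither uniqueness nor mixing of Gibbs measures is assumed. What remains open is listed in Remark \ref{rem:open}.

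\section{The finite particle dynamics}

\subsection{Conditions on the potential}\label{sub:cond}

Let $d\in\{1,2,3\}$ and $\phi(y)=\varphi(|y|)$ with $\varphi\in C^2((0,\infty))$. Put $\vartheta(r):=-r\varphi'(r)$. We assume that there are $s\ge2d$, $a\in(d,s]$, $\bar r\in(0,1]$ and $c,C>0$ such that
\begin{itemize}
\item[(R)] (\emph{repulsion}) $\vartheta(r)\ge cr^{-s}$ for $r\le\bar r$;
\item[(D)] (\emph{derivative bounds}) $|\varphi(r)|+r|\varphi'(r)|+r^2|\varphi''(r)|\le C(r^{-s}+r^{-a})$ for $r>0$.
\end{itemize}
After decreasing $\bar r$ and $c$, also $\varphi(r)\ge cr^{-s}$ for $r\le\bar r$. The Lennard-Jones potential has $s=12$, $a=6$. We set
\[
p:=1+s/d\ge3 .
\]
Replacing $(\phi,\kappa,v,t)$ by $(\beta\phi,\sqrt\beta\kappa,\sqrt\beta v,t/\sqrt\beta)$ preserves (R) and (D). We therefore take $\beta=1$.

Throughout, $L$ is a large integer, $\T_L=(\R/L\Z)^d$, $N/L^d\to\bar\rho\in(0,\infty)$, and $T>0$ is fixed. Constants $c,C$ and those hidden in $\lesssim$ do not depend on $L$. We write $|\cdot|$ for Euclidean norms, $\|\cdot\|$ for the operator norm and $\|\cdot\|_q$ for the $L^q$ norm with respect to \emph{normalized} Lebesgue measure on a torus. The operator $\Delta^{-1}$ annihilates constants. Fix an even probability density $\theta\in C_c^\infty(\R^d)$ supported in the unit ball and put $\theta_R=R^{-d}\theta(\cdot/R)$.

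\subsection{Energy and pressure}

For a configuration $x\in\T_L^N$ of distinct points, the \emph{bonds} of particle $i$ are the vectors $w=x_i-x_j+Lk$ with $j\ne i$, $k\in\Z^d$. They form a set $\cB_i$. We write $j(w)=j$, $\hat w=w/|w|$ and $\sum_{i,w}=\sum_i\sum_{w\in\cB_i}$. Energy and forces are
\[
U=\tfrac12\sum_{i,w}\phi(w),\qquad F_i=-\nabla_{x_i}U=\sum_{w\in\cB_i}\vartheta(|w|)\frac{w}{|w|^2}.
\]
We also use
\[
e_i=1+\sum_{w\in\cB_i}(|w|^{-s}+|w|^{-a}),\qquad \cE=\sum_ie_i,\qquad r_i=1\wedge\min_{w\in\cB_i}|w|.
\]
For $z\in(\Z/L\Z)^d$ we write $i\in z$ if $x_i\in z+[0,1)^d$, and $n_z$ for the number of such $i$.

\begin{lemma}\label{lem:energy}
\begin{enumerate}
\item $\sum_{i\in z}r_i^d\lesssim1$ and $n_z^p\lesssim\sum_{i\in z}r_i^{-s}$. In particular $\sum_zn_z^p\lesssim\cE$.
\item The sum of $|w|^{-s}$ over those $w\in\cB_i$ with $r_{j(w)}\ge r_i$ is $\lesssim r_i^{-s}$.
\item $c\,\cE-CN\le U\le C\cE$.
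\end{enumerate}
\end{lemma}

\begin{proof}
The balls $B(x_i,r_i/2)$ are disjoint. This and H\"older's inequality with weights $r_i^d$ give (i). The vectors in (ii) are $r_i$-separated and have length at least $r_i$, and $s>d$. For (iii), the bonds longer than $\bar r$ contribute to $U$ and to $\cE$ at most
\[
C\sum_z\sum_{k\in\Z^d}n_zn_{z+k}(1+|k|)^{-a}\le C\sum_zn_z^2\le\delta\cE+C_\delta N
\]
in absolute value, for any $\delta>0$. On the other bonds $\phi(w)$ is comparable to $|w|^{-s}$.
\end{proof}

For a finite configuration in $\R^d$ we also write $U$ for its energy, without periodization. Let $Z(\Lambda,n)=\frac1{n!}\int_{\Lambda^n}e^{-U}$. The potential is superstable, tempered and has no hard core, so two classical facts apply. There is a continuous convex $f:[0,\infty)\to\R$ with $f(0)=0$ such that
\begin{equation}\label{free}
-|\Lambda|^{-1}\log Z(\Lambda,n)\to f(r)
\end{equation}
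when $\Lambda$ runs through growing dilates of a parallelepiped and $n/|\Lambda|\to r$, see \cite[Section 3.4]{Ru69}. Moreover $f\in C^1((0,\infty))$, which is the continuity of the pressure as a function of the density \cite{Ru70}. The pressure is $P(r):=rf'(r)-f(r)$, $P(0):=0$.

\begin{lemma}\label{lem:P}
$P$ is continuous, nondecreasing and positive on $(0,\infty)$. Both $f(r)$ and $P(r)$ lie between $cr^p-C$ and $C(1+r^p)$.
\end{lemma}

\begin{proof}
The proof of Lemma \ref{lem:energy} also applies without periodization and gives $f(r)\ge cr^p-C$. Putting one particle into each cube of side $r^{-1/d}/2$ around the points of a lattice of spacing $r^{-1/d}$ gives $f(r)\le r\log r+C(r+r^p)$. By convexity $P$ is nondecreasing and $0\le P(r)\le f(2r)-2f(r)$. This yields the upper bound and continuity at $0$. From $P=r^2(f/r)'$ we get $P(Ar)/r\ge f(Ar)/(Ar)-f(r)/r$ for $A>1$. A large fixed $A$ gives the lower bound. Positivity follows because $f(r)/r\to-\infty$ as $r\to0$.
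\end{proof}

\subsection{Time averages}

The canonical Gibbs measure $\mu\propto e^{-U-|v|^2/2}dx\,dv$ is invariant for the periodic version of \eqref{langevin}, and particles do not collide, see \cite{CG10}. Let $\PP$ be the law of the stationary process on $[0,\tau]$, $\tau:=\kappa L^2T$. Let $\mathcal G$ be the standard Gaussian measure on $\R^{dN}$.

\begin{lemma}\label{lem:dyn}
\begin{enumerate}
\item For every $K_0$ there is $K$ such that
$\PP\big(\sup_{t\le\tau}(\cE+|v|^2)>KN\big)\le e^{-K_0N}$.
\item If $V(x,v)$ is measurable and locally bounded and $\int e^{V(x,v)}\mathcal G(dv)\le1$ for all $x$, then $E_\PP\exp\big(\frac\kappa2\int_0^tV\,dt'\big)\le1$ for $t\le\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\mathcal H=U+|v|^2/2$. By It\^o's formula $\exp(\mathcal H/2-\kappa dNt/2)$ is a supermartingale. The lattice placement above gives $\int e^{-U}\ge N!\,e^{-CN}$, and $U\ge-CN$, so $\mu(e^{\mathcal H/2})\le e^{CN}$. Apply the maximal inequality on each time interval of length one, sum over the intervals and use Lemma \ref{lem:energy}(iii).

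(ii) Suppose first that $U$ is $C^2$ on all of $\T_L^N$ and that $V$ is bounded with $\int e^Vd\mathcal G\le e^\delta$. Then $C_c^\infty$ is a core for the generator $\mathcal L$ in $L^2(\mu)$ by \cite{CG08}, and on it $\int u\mathcal Lu\,d\mu=-\kappa\int|\nabla_vu|^2d\mu$. For each $x$ the entropy inequality and the Gaussian logarithmic Sobolev inequality give
\[
\int Vu^2d\mathcal G\le2\int|\nabla_vu|^2d\mathcal G+\delta\int u^2d\mathcal G .
\]
So the Feynman--Kac semigroup of $\mathcal L+\kappa V/2$ has norm at most $e^{\kappa\delta t/2}$. Now replace the singular $U$ by increasing $C^2$ truncations which agree with $U$ on $\{U\le k\}$. For fixed $N$ the stationary path laws converge in total variation as $k\to\infty$, because there are no collisions. Finally truncate $V$ at $\pm k$, so that $\delta=e^{-k}$ is possible, and use Fatou's lemma.
\end{proof}

A sequence of path laws $\QQ$, indexed by some sequence $L\to\infty$, is called \emph{admissible} if for some $K$ the relative entropy satisfies $\Ent(\QQ|\PP)\le KN$ and $\cE+|v|^2\le KN$ on $[0,\tau]$, $\QQ$-a.s. For such a sequence we put
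\[
\langle G\rangle:=\frac1\tau\int_0^\tau E_\QQ\,G(x(t),v(t))\,dt .
\]
Constants may now depend on $K$. All suprema and pointwise estimates of functions of $x$ refer to the compact set $\Omega_K=\{\cE\le KN\}$. For a vector field $\xi$ on $\T_L^N$, $D\xi$ is its $dN\times dN$ Jacobian, and $D_h$ denotes the derivative in direction $h\in\R^{dN}$.

\begin{lemma}\label{lem:avg}
Let $A(x)$ be a measurable $dN\times dN$ matrix field and let $\xi$ be a vector field which is $C^1$ near $\Omega_K$. For an admissible sequence the following holds.
\begin{enumerate}
\item If $\Theta\ge4\sup\|A\|$, then $|\langle v\cdot Av-\tr A\rangle|\le C\Theta NL^{-2}+2\Theta^{-1}\langle\|A\|_{HS}^2\rangle$.
\item If $\sup\|A\|\lesssim1$, then $\langle|v\cdot Av-\tr A|\rangle=o(N)$.
\item $|\langle v\cdot D\xi\,v+\xi\cdot F\rangle|\lesssim L^{-1}\sqrt N\sup|\xi|$.
\item $|\langle\dv\xi+\xi\cdot F\rangle|\lesssim L^{-1}\big(\sqrt N\sup|\xi|+N\sup\|D\xi\|\big)$.
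\end{enumerate}
\end{lemma}

\begin{proof}
Set all fields to zero outside $\Omega_K$. Lemma \ref{lem:dyn}(ii) with $V=G-\log\int e^Gd\mathcal G$ and the entropy inequality give
\begin{equation}\label{maxwell}
\langle G\rangle\le\av{\log\int e^G\,d\mathcal G}+CNL^{-2}.
\end{equation}
If $\|A\|\le1/4$, diagonalizing the symmetric part shows $\log\int e^{v\cdot Av-\tr A}d\mathcal G\le2\|A\|^2_{HS}$. Thus $G=\pm\Theta^{-1}(v\cdot Av-\tr A)$ gives (i). The choice $G=L^{-1/2}|v\cdot Av-\tr A|$ bounds the quantity in (ii) by $CL^{1/2}(1+N/L)$.

For (iii) we use the identity
\[
v\cdot\xi\,\Big|_0^\tau=\int_0^\tau(v\cdot D\xi\,v+\xi\cdot F-\kappa v\cdot\xi)\,dt+\sqrt{2\kappa}\int_0^\tau\xi\cdot dB,
\]
which holds $\QQ$-a.s.\ because $\QQ\ll\PP$. The left side is $O(\sqrt N\sup|\xi|)$. Taking multiples of $v\cdot\xi$ in \eqref{maxwell} gives $|\langle v\cdot\xi\rangle|\lesssim L^{-1}\sqrt N\sup|\xi|$. The entropy inequality for the exponential martingales gives $|E_\QQ\int\xi\cdot dB|\le\sqrt{2KN\tau}\sup|\xi|$. Divide by $\tau$. Finally, (iv) follows from (iii) and from (i) with $\Theta=L\sup\|D\xi\|$.
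\end{proof}

\section{Uniform integrability of the stress}

In this section an admissible sequence is fixed. The three test fields are constructed in Sections \ref{sub:ot}, \ref{sub:newton} and \ref{sub:short}.

\subsection{Monotone displacements}\label{sub:ot}

The first lemma shows that under a monotone displacement the attractive bonds do little work.

\begin{lemma}\label{lem:mono}
Let $b$ be an $L\Z^d$-periodic Lipschitz vector field such that $y+b(y)=\nabla\Psi(y)$ with $\Psi$ convex. For $w\in\cB_i$ put $q_w:=1+(b(x_i)-b(x_i-w))\cdot w/|w|^2\ge0$. Then
\[
\sum_ib(x_i)\cdot F_i\ge c\sum_{i,w:\,|w|\le\bar r}|w|^{-s}q_w-CN\|\Delta\Psi\|_3 .
\]
\end{lemma}

\begin{proof}
The left side equals $\frac12\sum_{i,w}\vartheta(|w|)(q_w-1)$, and $\|\Delta\Psi\|_3\ge\|\Delta\Psi\|_1=d$. So it suffices to bound $\sum_{|w|>\bar r}|w|^{-a}q_w$.

Subtract from $\Psi$ its tangent plane at $x_i$. Then $\Psi\ge0$ and $q_w|w|^2\le\Psi(x_i-2w)$. By subharmonicity this is at most $C$ times the mean of $\Psi$ over the sphere of radius $4|w|$ around $x_i$. On that sphere $\Psi\le4|w|\partial_r\Psi$. The divergence theorem therefore gives $q_w\lesssim|w|^{-d}\int_{B(x_i,4|w|)}\Delta\Psi$.

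For $R\ge\bar r$ let $R^d\mathfrak n_R(y)$ be the number of points of the periodically extended configuration in $B(y,10R)$. By Lemma \ref{lem:energy}(i), $\|\mathfrak n_R\|_3\lesssim1$. Hence the bonds with $R<|w|\le2R$ contribute at most
\[
CR^{d-a}\int_{\T_L}\mathfrak n_R^2\,\Delta\Psi\lesssim R^{d-a}N\|\Delta\Psi\|_3 .
\]
Sum over $R=2^k\bar r$, $k\ge0$.
\end{proof}

\begin{lemma}\label{lem:ot}
For $0<\eta\le1$ let $S_i^\eta:=\sum_{w\in\cB_i,\,|w|\le\eta/2}|w|^{-s}\,\hat w\otimes\hat w$. The smallest eigenvalues of these matrices satisfy $\langle\sum_i\lambda_{\min}(S_i^\eta)\rangle\lesssim\eta^{1/3}N$, uniformly in $\eta$.
\end{lemma}

\begin{proof}
We may assume $\eta\le\bar r$. For $x\in\T_L^N$ define
\[
\Phi(x):=\min\ \frac12\sum_i\Big(\int|z|^2\nu_i(dz)+\eta|\xi_i|^2\Big),\qquad \xi_i:=\int z\,\nu_i(dz).
\]
The minimum is over probability measures $\nu_1,\dots,\nu_N$ on $\R^d$ whose images on $\T_L$ under $z\mapsto x_i+z$ add up to $NL^{-d}$ times Lebesgue measure. It is attained by tightness, and $|\xi|^2\le2\Phi\lesssim NL^2$. Translating each $\nu_i$ by $-h_i$ shows
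\[
\Phi(x+h)\le\Phi(x)+(1+\eta)\big(-\xi\cdot h+|h|^2/2\big).
\]
So $\Phi$ is semiconcave, $\xi=-\nabla\Phi/(1+\eta)$ a.e., and mollifications of $\xi$ have Jacobian $\ge-\Id$. Apply Lemma \ref{lem:avg}(iii) to these. Since $\QQ\ll\PP$, dominated convergence gives
\begin{equation}\label{otwork}
\langle\xi\cdot F\rangle\le\langle|v|^2\rangle+CN\le CN .
\end{equation}

Now fix $x$ and a minimizer. The constraint is convex, so $(\nu_i)$ also minimizes the linearized cost $\sum_i\int|z+\eta\xi_i|^2d\nu_i$, with the $\xi_i$ frozen. It is thus an optimal quadratic transport on the torus from the points $x_i-\eta\xi_i$ to the uniform measure. By Kantorovich duality there is a convex function $\psi$ on $\R^d$, with $\psi-|\cdot|^2/2$ periodic, such that
\begin{equation}\label{subdiff}
x_i+z\in\partial\psi(x_i-\eta\xi_i)\quad\text{for $\nu_i$-a.e.\ $z$, and hence also for $z=\xi_i$.}
\end{equation}
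Let $\psi_\eta(y)=\min_{y'}(\psi(y')+|y-y'|^2/2\eta)$ and $\Psi(y)=\psi_\eta((1+\eta)y)/(1+\eta)$. Then $\Psi$ is convex, $\nabla\Psi$ is $2/\eta$-Lipschitz and $b(y)=\nabla\Psi(y)-y$ is periodic. From $(1+\eta)x_i=(x_i-\eta\xi_i)+\eta(x_i+\xi_i)$ and \eqref{subdiff} we get $b(x_i)=\xi_i$. Since $0\le\Delta\Psi\le2d/\eta$ and $\|\Delta\Psi\|_1=d$, we have $\|\Delta\Psi\|_3\lesssim\eta^{-2/3}$. Lemma \ref{lem:mono} yields
\begin{equation}\label{otlower}
\xi\cdot F\ge c\sum_{i,w:\,|w|\le\eta/2}|w|^{-s}(1+q_w)-C\eta^{-2/3}N .
\end{equation}

Let $w\in\cB_i$, $|w|\le\eta/2$, $j=j(w)$ and $\zeta=\xi_i-\xi_j$. By \eqref{subdiff} and monotonicity of $\partial\psi$, the function $z\mapsto(w+z-\xi_j)\cdot(w-\eta\zeta)$ is nonnegative $\nu_i$-a.e. Its mean is therefore at least half its mean absolute deviation:
\[
|w|^2(1+q_w)-\eta|\zeta|^2\ge(w+\zeta)\cdot(w-\eta\zeta)\ge\frac12\int|(z-\xi_i)\cdot(w-\eta\zeta)|\,\nu_i(dz).
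\]
Put $t=\eta|\zeta|/|w|$ and $k(z)=(z-\xi_i)/(1\vee|z-\xi_i|)$. As $|k|\le1$ and $2|w|\le\eta$,
\[
1+q_w\ge\frac1\eta\int\Big(t^2+(|k\cdot\hat w|-t)_+^2\Big)d\nu_i\ge\frac1{2\eta}\int(k\cdot\hat w)^2d\nu_i .
\]
The density of $\nu_i$ is at most $NL^{-d}$, so $\int|k|^2d\nu_i\ge c$. Hence the sum in \eqref{otlower} is at least $c\eta^{-1}\sum_i\lambda_{\min}(S_i^\eta)$, and \eqref{otwork} completes the proof.
\end{proof}

\subsection{Particles in unstable positions}\label{sub:newton}

Lemma \ref{lem:ot} says nothing about a particle whose close neighbours lie on a line or a plane through it. To treat such particles let $\omega(r)=r^{-s-2}+r^{-a-2}$ and define the $C^1$ functions
\[
M_i=\sum_{w\in\cB_i}\omega(|w|)\,\hat w\otimes\hat w,\qquad m_i=1+\tr M_i+|F_i|^{\frac{s+2}{s+1}},\qquad \ell_i=m_i^{-\frac1{s+2}}.
\]
For $h\in\R^{dN}$ put $[h]_i=|h_i|+m_i^{-1}\sum_{w\in\cB_i}\omega(|w|)|h_{j(w)}|$.

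\begin{lemma}\label{lem:deriv}
\begin{enumerate}
\item $\ell_i\le r_i$, $|F_i|\le m_i\ell_i$ and $\ell_i^{-s}\lesssim e_i$.
\item $|D_hF_i|+\ell_i|D_hM_i|+\ell_i|D_hm_i|\lesssim m_i[h]_i$ and $|D_h\ell_i|\lesssim[h]_i$.
\item $\sum_i[h]_i^2\lesssim|h|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $|w|^{-1}\le e_i^{1/s}$ on $\cB_i$, we have $\tr M_i\le e_i^{1+2/s}$ and $|F_i|\lesssim e_i^{1+1/s}$. This gives the last claim in (i), and the others are immediate. Part (ii) follows from (D), $|\omega'(r)|\lesssim\omega(r)/r$ and $|w|\ge\ell_i$.

For (iii) regard $|h_j|$ as a function on the periodically extended configuration. Write $\omega$ as a mixture of indicators of intervals $[0,r]$. A ball around $x_i$ which contains a copy of another particle contains at most $C$ times as many copies of $x_i$ as of that particle. So $[h]_i$ is at most $C$ times the centered maximal function at $x_i$ with respect to counting measure. For any Radon measure on $\R^d$ this maximal operator is bounded on $L^2$, with a constant depending only on $d$ \cite[Theorem 2.19]{Ma95}. The periodic version follows by restricting to bounded radii and exhausting $\R^d$ by cubes.
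\end{proof}

\begin{lemma}\label{lem:newton}
Let $\alpha:=1/12$ and $W_i:=(\ell_i^{s+\alpha}+L^{-2})^{-1}$. Then $\langle\sum_iW_i\rangle\lesssim N$.
\end{lemma}

\begin{proof}
Put $\lambda_i=\lambda_{\min}(M_i)/m_i$. For $\eta\le1$ we have $M_i\le2\ell_i^{-2}S_i^\eta+4\eta^{-2}e_i\Id$. If $\ell_i\le\eta^2$, it follows that $\ell_i^{-s}\lambda_i\le2\lambda_{\min}(S_i^\eta)+4\eta^2e_i$. Lemma \ref{lem:ot} with $\eta=2^{-k}$, $k\ge0$, gives
\begin{equation}\label{caged}
\av{\sum_i\ell_i^{-s-\alpha}\lambda_i}\lesssim N\sum_k2^{2\alpha k-k/3}\lesssim N .
\end{equation}

For a constant $\delta\in(0,1)$ to be chosen, define
\[
\Pi_i=\delta\,(\delta\Id+M_i/m_i)^{-1},\qquad \xi_i=W_im_i^{-1}\Pi_iF_i .
\]
The eigenvalues of $M_i/m_i$ lie in $[0,1]$, so
\[
\tfrac\delta2\Id\le\Pi_i\le\Id,\qquad \tr(\Pi_iM_i)\le d\delta m_i,\qquad \tr\Pi_i\ge1-\lambda_i/\delta .
\]
By Lemma \ref{lem:deriv}, $|D_h(W_im_i^{-1}\Pi_i)|\le C_\delta W_i[h]_i/(m_i\ell_i)$, and so $|D_h\xi_i|\le C_\delta W_i[h]_i$. Also $|\xi_i|\le W_i\ell_i$. Since $W_i\le L^2\wedge\ell_i^{-s-\alpha}$, we obtain
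\begin{equation}\label{newtonnorms}
|\xi|^2\lesssim L^2N,\qquad \|D\xi\|\le C_\delta L^2,\qquad \|D\xi\|_{HS}^2\le C_\delta L^2\sum_iW_i .
\end{equation}

The Hessian of $\phi$ at $w$ is $(\varphi''-\varphi'/|w|)\hat w\otimes\hat w+(\varphi'/|w|)\Id$. Thus (R) and (D) give
\[
\nabla_{x_i}^2U\le CM_i-c\,(\tr M_i)\Id+Ce_i\Id .
\]
Using $\tr M_i=m_i-1-|F_i|^{(s+2)/(s+1)}$, we find
\begin{multline*}
\dv_{x_i}\xi_i+\xi_i\cdot F_i\\
\ge\frac{W_i}{m_i}\Big(cm_i\tr\Pi_i-C\delta m_i-Ce_i+\frac\delta2|F_i|^2-C|F_i|^{\frac{s+2}{s+1}}-C_\delta\frac{|F_i|}{\ell_i}\Big).
\end{multline*}
The last three terms in the bracket sum to at least $-C_\delta\ell_i^{-2}$. Moreover $W_i/m_i\le\ell_i^{2-\alpha}\le1$ and $\ell_i^{-\alpha}\lesssim e_i$. Fix $\delta$ with $C\delta\le c/2$. Then
\[
\dv\xi+\xi\cdot F\ge\sum_i\big(cW_i-C\ell_i^{-s-\alpha}\lambda_i-Ce_i\big).
\]
On the other hand, \eqref{newtonnorms} and Lemma \ref{lem:avg}(i),(iii) with $\Theta=\Theta_0L^2$ give
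\[
\langle\dv\xi+\xi\cdot F\rangle\le C\Theta_0N+C\Theta_0^{-1}\av{\sum_iW_i}.
\]
Choose the constant $\Theta_0$ large and use \eqref{caged}.
\end{proof}

\subsection{The shortest bonds}\label{sub:short}

The weights $W_i$ stop growing at the length $\ell_*:=L^{-2/(s+\alpha)}$. Shorter bonds need a separate argument.

\begin{lemma}\label{lem:short}
There is $\alpha'>0$ such that $\langle\sum_{i,w:\,|w|\le\ell_*}|w|^{-s}\rangle\lesssim NL^{-\alpha'}$.
\end{lemma}

\begin{proof}
Let $\chi$ be smooth and nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $n=\sum_i\chi(\ell_i/2\ell_*)^2$. Every particle contributing to $n$ has $W_i\gtrsim L^2$. By Lemma \ref{lem:newton} and $d\le3$,
\begin{equation}\label{few}
\langle n\rangle\lesssim NL^{-2}\lesssim N^{1/3}.
\end{equation}
For small $\alpha'>0$ set $n_*=L^{\alpha'}N^{1/3}$ and $R=L^{\alpha'}n_*\ell_*$. Then $R\ge\ell_*$ and $R/L\lesssim L^{2\alpha'}\ell_*\to0$. Since $\sum_zn_z^2\lesssim N$, a ball of radius $2R$ contains at most $N_R:=C(1+R)^{d/2}N^{1/2}$ particles. For $\alpha'$ small, $N_R\lesssim NL^{-4\alpha'}$, and hence
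\begin{equation}\label{NR}
R\sqrt{N_R}/\ell_*\lesssim N^{5/6}.
\end{equation}
Define on $\T_L$
\[
u_i=\frac{\chi(\ell_i/\ell_*)}{n_*+n},\qquad k(y)=\frac{y\,\chi(|y|/R)}{\sqrt{\ell_*^2+|y|^2}},\qquad b(y)=R\sum_iu_ik(y-x_i),
\]
and let $\xi_j=b(x_j)$. The field $k$ is a gradient with $|k|\le1$, $|\nabla k|\lesssim(\ell_*+|y|)^{-1}$ and $\nabla k\ge-C_1R^{-1}\Id$. On $\{|y|\le\ell_*\}$ it satisfies $\nabla k\ge c\ell_*^{-1}\Id$. At most $n$ indices have $\ell_i\le2\ell_*$, so $\sum_iu_i\le1$, $\nabla b\ge-C_1\Id$ and $|\xi|\le L\sqrt N$.

The Jacobian $D\xi$ is the sum of the block diagonal matrix $(\nabla b(x_j))_j$ and the matrix $A$ given by
\[
(Ah)_j=R\sum_i\big((D_hu_i)\,k(x_j-x_i)-u_i\nabla k(x_j-x_i)h_i\big).
\]
Lemma \ref{lem:deriv} gives $|D_hn|\lesssim\sqrt n\,|h|/\ell_*$ and
\[
|D_hu_i|+\frac{u_i|h_i|}{\ell_*}\lesssim 1_{\{\ell_i\le2\ell_*\}}\frac{[h]_i+|h|(n_*+n)^{-1/2}}{\ell_*(n_*+n)} .
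\]
The $i$-th summand of $A$ has rank at most $d+1$ and affects at most $N_R$ indices $j$. By \eqref{NR} the trace norm of $A$ is therefore $\lesssim N^{5/6}$, and so are $|\tr A|$ and $\|A\|_{HS}$. Summing the last display over $i$ with the Cauchy--Schwarz inequality and Lemma \ref{lem:deriv}(iii), we also get $\|A\|\lesssim N^{5/6}n_*^{-1/2}\le N^{2/3}\lesssim L^2$. Lemma \ref{lem:avg}(i) with $\Theta=CL^2$ shows $|\langle v\cdot Av\rangle|\lesssim N$. Then Lemma \ref{lem:avg}(iii) gives $\langle\xi\cdot F\rangle\le CN$.

Lemma \ref{lem:mono} applies to $b/C_1$. For $\alpha'$ small,
\[
\|\Delta\Psi\|_3\lesssim1+R\|\nabla k\|_3\lesssim1+L^{2\alpha'}\ell_*^{d/3}(\log L)^{1/3}\lesssim1 .
\]
If $w\in\cB_i$ and $|w|\le\ell_*$, then $\ell_i\le\ell_*$ and $q_w\gtrsim Ru_i/\ell_*=L^{\alpha'}n_*/(n_*+n)$. So the claimed bound holds on $\{n\le n_*\}$. The complement has $\langle\cdot\rangle$-probability $O(L^{-\alpha'})$ by \eqref{few}, and there we use $\cE\le KN$.
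\end{proof}

\subsection{The stress tensor}

The configurational stress of Irving and Kirkwood \cite{IK50} is the matrix valued measure
\[
\sigma=\sum_i\delta_{x_i}\Id+\frac12\sum_{i,w}\vartheta(|w|)\,\hat w\otimes\hat w\int_0^1\delta_{x_i-tw}\,dt
\]
on $\T_L$. Its total variation is $\lesssim\cE$, and for periodic $C^1$ fields $b$
\begin{equation}\label{IK}
\sum_i\big(\dv b(x_i)+b(x_i)\cdot F_i\big)=\int\nabla b:d\sigma .
\end{equation}
Put $\sigma^R=\theta_R*\sigma$ and $\rho^R=\theta_R*\sum_i\delta_{x_i}$. We can now prove the main result of this section.

\begin{theorem}\label{thm:ui}
Let $\bar p=1+\alpha/(s+d)$. For every admissible sequence the following holds.
\begin{enumerate}
\item $\lim_{\delta\to0}\limsup_{L\to\infty}N^{-1}\big\langle\sum_{i,w:\,|w|\notin[\delta,1/\delta]}(|w|^{-s}+|w|^{-a})\big\rangle=0$.
\item Uniformly in $1\le R\le L$ we have $|\sigma^R|+(\rho^R)^p+P(\rho^R)\le X+X'$, with nonnegative random fields satisfying $\langle\|X\|_{\bar p}^{\bar p}\rangle\lesssim1$ and $\langle\|X'\|_1\rangle\lesssim L^{-\alpha'}$.
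\end{enumerate}
\end{theorem}

\begin{proof}
If $r_i>\ell_*$, then $r_i^{-s-\alpha}\le2W_i$. Hence Lemmas \ref{lem:newton} and \ref{lem:short} give
\begin{equation}\label{moments}
\av{\sum_{r_i>\ell_*}r_i^{-s-\alpha}}\lesssim N,\qquad\av{\sum_{r_i\le\ell_*}r_i^{-s}}\lesssim NL^{-\alpha'}.
\end{equation}
Assign each bond of length at most $1$ to an endpoint with the smaller $r_i$. By Lemma \ref{lem:energy}(ii) the bonds assigned to $i$ have total weight $\lesssim r_i^{-s}$. So the bonds shorter than $\delta$ contribute $O(\delta^\alpha+L^{-\alpha'})$ in (i). Those longer than $1/\delta$ contribute at most $C\delta^{a-d}N^{-1}\sum_zn_z^2$.

For (ii), by Jensen's inequality it suffices to decompose $n_z^p$ and the mass which $|\sigma|$ gives to the cube at $z$. The quantity $n_z^p$, the Dirac masses and the bonds of length at most $1$ are controlled by $\sum_{i\in z'}r_i^{-s}$, summed over the cubes $z'$ equal or adjacent to $z$. The terms with $r_i\le\ell_*$ form $X'$. For the others, H\"older's inequality with weights $r_i^d$ gives $(\sum r_i^{-s})^{\bar p}\lesssim\sum r_i^{-s-\alpha}$ in each cube, and \eqref{moments} applies. The contribution of the longer bonds is bounded by a sum over $k\in\Z^d$ of averages of translates of $z\mapsto C(1+|k|)^{-a}n_zn_{z+k}$. It is bounded in the normalized $\ell^{3/2}$ norm, and $\bar p<3/2$.
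\end{proof}

\section{Local equilibrium}

\subsection{The virial theorem}

For a locally finite $\gamma\subset\R^d$ we define bonds, $\sigma^R$ and $\rho^R$ as above, without periodization. A translation invariant point process $\nu$ has \emph{finite energy} if the sum of the $e_i$ over the points in the unit cube has finite mean. Let $\Lambda=(-R/2,R/2)^d$, $R\in\mathbb N$, let $\gamma_\Lambda=\gamma\cap\Lambda$, and let $U^{\rm ext}$ be the interaction energy of $\gamma_\Lambda$ with $\gamma\setminus\Lambda$. We call $\nu$ \emph{canonical Gibbs} if for each such $\Lambda$, given $\gamma\setminus\Lambda$ and $n=\sharp\gamma_\Lambda$, the points in $\Lambda$ have density proportional to $e^{-U-U^{\rm ext}}$.

Results of the following kind are in \cite{OVY93,Uc00}. We include a proof for our potentials.

\begin{lemma}\label{lem:virial}
If $\nu$ is translation invariant, canonical Gibbs and of finite energy, then $\sigma^R(0)-P(\rho^R(0))\Id\to0$ in $\nu$-probability as $R\to\infty$.
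\end{lemma}

\begin{proof}
Let $\varrho$ and $\mathfrak m(dw)$ be the conditional expectations, given the invariant $\sigma$-field, of the number of points in the unit cube and of $\frac12\sum_{i,w}\delta_w$, summed over these points. By the ergodic theorem, in $L^1(\nu)$,
\[
\rho^R(0)\to\varrho,\qquad R^{-d}n\to\varrho,\qquad\sigma^R(0)\to\varrho\,\Id+\int\vartheta(|w|)\,\hat w\otimes\hat w\,d\mathfrak m .
\]
By finite energy, the mean of the sum of $|w|^{-s}+|w|^{-a}$ over the bonds leaving $\Lambda$ is $o(R^d)$. So also $R^{-d}U^{\rm ext}\to0$ and $R^{-d}U(A\gamma_\Lambda)\to e(A):=\int\phi(Aw)\,d\mathfrak m$ for each $d\times d$ matrix $A$ with $D:=\det A>0$.

Let $Z_\gamma=\frac1{n!}\int_{\Lambda^n}e^{-U-U^{\rm ext}}$. On $((1-\delta)\Lambda)^n$ we have $|U^{\rm ext}|\le C_\delta n\sum_{y\in\gamma\setminus\Lambda}|y|^{-a}=o(R^d)$ a.s. Restricting the integral to this set, using \eqref{free} and letting $\delta\to0$, we get $\liminf R^{-d}\log Z_\gamma\ge-f(\varrho)$ a.s. By the Gibbs property and a linear change of variables,
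\[
\exp\big(U(\gamma_\Lambda)+U^{\rm ext}-U(A\gamma_\Lambda)\big)\,\frac{D^nZ_\gamma}{Z(A\Lambda,n)}
\]
has mean one. Markov's inequality and \eqref{free} now yield
\[
e(A)-e(\Id)\ge Df(\varrho/D)-f(\varrho)+\varrho\log D
\]
a.s., for all rational $A$ and then by continuity for all $A$. Equality holds at $A=\Id$. On $\{\varrho>0\}$ both sides are differentiable there, so the derivatives agree:
$-\int\vartheta\,\hat w\otimes\hat w\,d\mathfrak m=(\varrho-P(\varrho))\Id$. On $\{\varrho=0\}$ this holds because $\mathfrak m=0$.
\end{proof}

\subsection{Weak limits of local distributions}

\begin{lemma}\label{lem:one}
Every admissible sequence has a subsequence along which
\[
\lim_{R\to\infty}\limsup_{L\to\infty}\big\langle\|\sigma^R-P(\rho^R)\Id\|_1\big\rangle=0 .
\]
\end{lemma}

\begin{proof}
Let $\nu_L$ be the law of $\gamma^y=\{x_i-y+Lk\mid i\le N,\ k\in\Z^d\}$, with $x$ distributed according to $\langle\cdot\rangle$ and $y$ uniform on $\T_L$. The intensities are bounded, so a subsequence converges weakly to a translation invariant $\nu$. By lower semicontinuity $\nu$ has no multiple points and has finite energy. We claim that it is canonical Gibbs.

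Fix $\Lambda$ and $n\ge1$. Let $O$ be the set of $n$-tuples of distinct points of $\Lambda$, and let $\zeta\in C_c^\infty(O;\R^{dn})$ be equivariant under permutations. Let $u:\R^d\to[0,1]$ be smooth, zero on $\Lambda$ and one outside a compact set. Put $u(\gamma)=\prod_{y\in\gamma\setminus\Lambda}u(y)$. If $\sharp\gamma^y_\Lambda=n$, let $\xi^y$ be the vector with components $\zeta(\gamma^y_\Lambda)u(\gamma^y)$ at the particles in $y+\Lambda$ and $0$ at the others. Otherwise let $\xi^y=0$. This is smooth in $x$, since it is a sum over $n$-element sets of particles of $\zeta$ times the product of $u$ over all other particles. From $|\nabla u|^2\lesssim1-u$ and
\[
\sum_j(1-u(y_j))\prod_{l\ne j}u(y_l)\le1
\]
we see that $|D_h\xi^y|^2\lesssim\sum_{|x_j-y|\le C}|h_j|^2$. For each $i$, $\xi_i^y$ vanishes outside a set of $y$ of volume $|\Lambda|$. Hence $\xi=\int_{\T_L}\xi^ydy$ satisfies $|\xi|^2\lesssim N$ and $\|D\xi\|\lesssim1$, and Lemma \ref{lem:avg}(iv) gives
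\[
E_{\nu_L}\Big[1_{\{\sharp\gamma_\Lambda=n\}}\big(\dv\zeta-\zeta\cdot\nabla(U+U^{\rm ext})\big)u(\gamma)\Big]\to0 .
\]
(The forces of a particle's own copies cancel.) If the force is cut off smoothly at a large distance, the integrand becomes continuous and is bounded by a multiple of a local particle number, which is uniformly integrable. The remainder is uniformly small in $L^1$. So the expectation under $\nu$ vanishes. By the monotone class theorem $u(\gamma)$ may be replaced by any bounded measurable function of $\gamma\setminus\Lambda$.

Take a countable dense family of $\zeta$. We conclude that the symmetrized conditional law of $\gamma_\Lambda$, multiplied by $e^{U+U^{\rm ext}}$, has zero distributional gradient in $O$. The set $O$ is connected for $d\ge2$, and for $d=1$ permutations act transitively on its components. This proves the claim.

Let $Z_R=|\sigma^R(0)-P(\rho^R(0))\Id|$. With a continuous cutoff of very short and very long bonds, $Z_R$ is a continuous function of $\gamma$. By Theorem \ref{thm:ui}(i) its law under $\nu_L$ therefore converges to its law under $\nu$. Theorem \ref{thm:ui}(ii) gives $\limsup_LE_{\nu_L}Z_R\le E_\nu(Z_R\wedge M)+CM^{1-\bar p}$. Let $R\to\infty$, using Lemma \ref{lem:virial}, and then $M\to\infty$.
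\end{proof}

\subsection{Macroscopic blocks}

At a phase transition the density may oscillate on intermediate scales. The next lemma shows that the pressure does not.

\begin{lemma}\label{lem:two}
Let $S=S_L$ satisfy $S\to\infty$ and $S/L\to0$. For every admissible sequence, $\langle\|\sigma^S-P(\rho^S)\Id\|_1\rangle\to0$.
\end{lemma}

\begin{proof}
It suffices to argue along a subsequence as in Lemma \ref{lem:one}. For fixed $R\ge1$ let $g(r)=r/(1+r)$ and
\[
Y=g(\rho^R),\qquad b=\nabla\Delta^{-1}(Y-\theta_S*\theta_S*Y),\qquad \xi_i=(\theta_R*b)(x_i).
\]
The Calder\'on--Zygmund inequality gives $\|\nabla b\|_q\le C_q$ for $q<\infty$. It also gives $\|b\|_4\lesssim S$, because $\delta_0-\theta_S*\theta_S$ is the divergence of a vector measure of mass $O(S)$. Since $|\nabla Y|\lesssim N$, splitting the singular kernel at radius $1/N$ gives $\|\nabla b\|_\infty\lesssim\log L$. For any periodic field $b'$,
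\begin{equation}\label{sample}
\sum_i|(\theta_R*b')(x_i)|^2\le\int_{\T_L}\rho^R|b'|^2\lesssim N\|b'\|_4^2 .
\end{equation}
Thus $|\xi|\lesssim S\sqrt N$.

The Jacobian $D\xi$ is the sum of the block diagonal matrix $(\theta_R*\nabla b(x_i))_i$ and the matrix $A$ with $(Ah)_i=(\theta_R*D_hb)(x_i)$. The Cauchy--Schwarz inequality, $|\nabla\theta|^2\lesssim\theta$ and $rg'(r)^2\le1$ give $\|D_hY\|_2^2\lesssim|h|^2/(R^2N)$. By Sobolev's inequality $\|D_hb\|_4\lesssim L\|D_hY\|_2$, so \eqref{sample} yields $\|A\|\lesssim L/R$. The kernel $\theta_R*\nabla\Delta^{-1}(\delta_0-\theta_S*\theta_S)$ is bounded by $CR^{1-d}$, and $\int_{\T_L}|\nabla_{x_i}Y|\lesssim1/R$. Hence $|\tr A|\lesssim NR^{-d}$. Lemma \ref{lem:avg}(iv) and \eqref{IK} now give
\[
\limsup_{L\to\infty}\Big|\av{L^{-d}\int\nabla b:\sigma^R}\Big|\lesssim\frac1R .
\]

Call a quantity \emph{negligible} if it tends to zero when first $L\to\infty$ and then $R\to\infty$. Let $E=|\sigma^R-P(\rho^R)\Id|$. By Theorem \ref{thm:ui}(ii), $E\lesssim E\wedge X+X'$. We have $\langle\|\nabla b\|_\infty\|X'\|_1\rangle\to0$. By Lemma \ref{lem:one} and interpolation, $\langle\|E\wedge X\|_q\rangle$ is negligible for $1<q<\bar p$. Consequently we may replace $\sigma^R$ by $P(\rho^R)\Id$ above, and
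\begin{equation}\label{cov}
\av{L^{-d}\int P(\rho^R)\dv b}=\av{L^{-d}\int\Cov_{\mathfrak p_y}(P,g)\,dy}
\end{equation}
is negligible. Here $\mathfrak p_y$ is the law of $\rho^R(y-y')$ when $y'$ has density $\theta_S$.

Let $P_M=P\wedge M$, and write $\overline{\mathfrak p}$ for the mean of a law $\mathfrak p$ on $[0,\infty)$. On the weakly compact set $\{\int r^p\,d\mathfrak p\le M\}$ the functions $\Cov_{\mathfrak p}(P_M,g)$ and $|\mathfrak p(P_M)-P_M(\overline{\mathfrak p})|$ are continuous and nonnegative. If the first vanishes, then $P_M$ is constant on the convex hull of the support, since $g$ is strictly increasing. Then the second vanishes too. As $P-P_M$ is nondecreasing, for every $\delta>0$ we get on this set
\[
|\mathfrak p(P_M)-P_M(\overline{\mathfrak p})|\le\delta+C_{M,\delta}\Cov_{\mathfrak p}(P,g).
\]
Apply this to $\mathfrak p_y$. The quantities $\int r^pd\mathfrak p_y$, $\mathfrak p_y(P)$ and $P(\overline{\mathfrak p_y})$ are at most $C(1+\theta_S*(X+X'))$, so Theorem \ref{thm:ui}(ii) allows us to let $M\to\infty$. By \eqref{cov}, $\langle\|\theta_S*P(\rho^R)-P(\theta_S*\rho^R)\|_1\rangle$ is negligible. By Lemma \ref{lem:one}, so is $\langle\|\theta_S*\sigma^R-P(\theta_S*\rho^R)\Id\|_1\rangle$. Finally
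\[
\|\theta_S*\sigma^R-\sigma^S\|_1+\|\theta_S*\rho^R-\rho^S\|_1\lesssim R/S\to0 .
\]
Continuity of $P$ and Theorem \ref{thm:ui}(ii) complete the proof.
\end{proof}

\begin{theorem}\label{thm:repl}
For every $\delta>0$,
\[
\lim_{\eps\to0}\limsup_{L\to\infty}L^{-d}\log\PP\Big(\frac1\tau\int_0^\tau\|\sigma^{\eps L}-P(\rho^{\eps L})\Id\|_1\,dt>\delta\Big)=-\infty .
\]
\end{theorem}

\begin{proof}
Otherwise there are $K_0$ and a sequence of pairs $(\eps,L)$ with $\eps\to0$ and $\eps L\to\infty$ along which the event has probability at least $e^{-K_0N}$. By Lemma \ref{lem:dyn}(i), for $K$ large its intersection with $\{\sup_t(\cE+|v|^2)\le KN\}$ has probability at least $\frac12e^{-K_0N}$. Conditioning $\PP$ on this intersection gives an admissible sequence which contradicts Lemma \ref{lem:two}.
\end{proof}

\section{The hydrodynamic limit}

From now on $t\in[0,T]$ is macroscopic time, $x_i$ and $v_i$ are evaluated at time $\kappa L^2t$, and $\T=\T_1$. The empirical density
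\[
\pi_t=L^{-d}\sum_i\delta_{x_i/L}
\]
is a random element of the space $\mathcal C$ of continuous paths of finite measures on $\T$, with the topology of weak convergence uniformly in time. Let $\cD\subset\mathcal C$ consist of the paths of densities with $\int\rho_t=\bar\rho$ and $\sup_t\|\rho_t\|_p<\infty$. For $\rho\in\cD$ and $H\in C^\infty([0,T]\times\T)$ put
\[
\cA_H(\rho)=\int\rho_TH_T-\int\rho_0H_0-\iint\big(\rho\,\partial_tH+P(\rho)\Delta H\big).
\]
We say that $\rho$ is a \emph{weak solution} of
\begin{equation}\label{forced}
\partial_t\rho=\Delta P(\rho)-\dv m
\end{equation}
if $\cA_H(\rho)=\iint m\cdot\nabla H$ for all $H$. Replacing $P(\rho)$ by $P(\theta_\eps*\rho)$ defines a continuous functional $\cA^\eps_H$ on $\mathcal C$. By Lemma \ref{lem:P}, $\cA^\eps_H\to\cA_H$ pointwise on $\cD$.

\subsection{Tightness and the martingale decomposition}

Let $\tilde B_i(t)=(\kappa L^2)^{-1/2}B_i(\kappa L^2t)$. For a bounded adapted vector field $u$ set
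\[
\mathcal M^u=\sqrt2\sum_i\int_0^Tu(t,x_i/L)\cdot d\tilde B_i .
\]
Its quadratic variation is $2L^d\int_0^T\pi_t(|u|^2)\,dt$.

\begin{lemma}\label{lem:mart}
\begin{enumerate}
\item The laws of $\pi$ under $\PP$ are exponentially tight with speed $L^d$.
\item For every $K_0$ there is $K'$ such that $\PP(\sup_t\|\theta_\eps*\pi_t\|_p>K')\le e^{-K_0N}$ whenever $1/L\le\eps\le1$.
\item $\lim_{\eps\to0}\limsup_{L\to\infty}L^{-d}\log\PP\big(|\cA^\eps_H(\pi)-L^{-d}\mathcal M^{\nabla H}|>\delta\big)=-\infty$ for all $H$ and $\delta>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $H\in C^\infty(\T)$ and $\lambda\in\R$ let $\xi_i=2\lambda(\kappa L)^{-1}\nabla H(x_i/L)$. Lemma \ref{lem:dyn}(ii) with $V=v\cdot\xi-|\xi|^2/2$ gives
\[
E_\PP\exp\big(\lambda L^d(\pi_t(H)-\pi_{t'}(H))\big)\le\exp\big(\lambda^2N\|\nabla H\|_\infty^2|t-t'|\big).
\]
Dyadic chaining, for a countable dense set of $H$, proves (i). Part (ii) follows from Lemmas \ref{lem:energy}(i) and \ref{lem:dyn}(i).

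For (iii) let $Y_t=L^{-d}\sum_i\big(H+(\kappa L)^{-1}v_i\cdot\nabla H\big)(t,x_i/L)$. In It\^o's formula the transport term of the first summand cancels the friction term of the second. With \eqref{IK} we obtain
\begin{align*}
Y_T-Y_0={}&\int_0^T\Big(\pi_t(\partial_tH)+L^{-d}\int\nabla^2H(t,y/L):\sigma(dy)\Big)dt+L^{-d}\mathcal M^{\nabla H}\\
&+L^{-d}\int_0^T\sum_i\big(v_i\cdot\nabla^2H\,v_i-\Delta H+(\kappa L)^{-1}v_i\cdot\partial_t\nabla H\big)\,dt .
\end{align*}
Consider an admissible sequence, and $\eps\to0$ with $\eps L\to\infty$. The terms containing $(\kappa L)^{-1}$ are $O(1/L)$. The rest of the second line tends to zero in $L^1(\QQ)$ by Lemma \ref{lem:avg}(ii), after approximating $\nabla^2H$ uniformly by step functions in time. Replacing $\sigma$ by $\sigma^{\eps L}$ costs $O(\eps)$. So Lemma \ref{lem:two} gives $E_\QQ|\cA_H^\eps(\pi)-L^{-d}\mathcal M^{\nabla H}|\to0$. Now argue as for Theorem \ref{thm:repl}.
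\end{proof}

With a view to Section \ref{sec:ldp} we allow a \emph{feedback}. By this we mean a vector field $u[\pi](t,y)$ which is a continuous function of $(t,y,\pi_t)$.

\begin{lemma}\label{lem:limit}
Let $\QQ$ be obtained from $\PP$ by changing the initial law to $\mu_0$, where $\Ent(\mu_0|\mu)\lesssim N$, and giving each $\tilde B_i$ the drift $\sqrt2\,u[\pi](t,x_i/L)$. Then the laws of $\pi$ are tight. Every accumulation point is concentrated on weak solutions $\rho\in\cD$ of \eqref{forced} with $m=2\rho\,u[\rho]$.
\end{lemma}

\begin{proof}
The feedback is bounded because the total mass is. By Girsanov's theorem
\begin{equation}\label{girsanov}
\Ent(\QQ|\PP)=\Ent(\mu_0|\mu)+L^dE_\QQ\int_0^T\pi_t(|u[\pi]|^2)\,dt\lesssim N .
\end{equation}
For every event $E$,
\begin{equation}\label{entineq}
\QQ(E)\log(1/\PP(E))\le\Ent(\QQ|\PP)+\log2 .
\end{equation}
So Lemma \ref{lem:mart}(i),(ii) give tightness and concentration of the limits on $\cD$. Under $\QQ$, the variable $L^{-d}\mathcal M^{\nabla H}-2\int\pi_t(u[\pi]\cdot\nabla H)\,dt$ has second moment $O(L^{-d})$. By Lemma \ref{lem:mart}(iii), under any accumulation point $\cA^\eps_H(\rho)\to2\iint\rho\,u[\rho]\cdot\nabla H$ in probability as $\eps\to0$. Use a countable dense set of $H$.
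\end{proof}

\subsection{The limiting equation}

\begin{lemma}\label{lem:H-1}
A weak solution $\rho\in\cD$ of \eqref{forced} with $m\in L^2$ belongs to $L^{p+1}((0,T)\times\T)$. If $\rho,\rho'\in L^{p+1}$ are weak solutions for $m,m'\in L^2$ with $\rho_0=\rho'_0$, then $\psi=(-\Delta)^{-1}(\rho'-\rho)$ satisfies
\begin{equation}\label{H-1}
\frac12\|\nabla\psi_t\|_2^2+\int_0^t\!\!\int(\rho'-\rho)\big(P(\rho')-P(\rho)\big)=\int_0^t\!\!\int(m'-m)\cdot\nabla\psi .
\end{equation}
\end{lemma}

\begin{proof}
Convolve \eqref{forced} with $\theta_\eps$ and test with $(-\Delta)^{-1}\theta_\eps*\rho$. Since $\rho_t$ is bounded in $L^2$ and $P(\rho_t)$ in $L^1$, this bounds $\iint(\theta_\eps*\rho)(\theta_\eps*P(\rho))$ uniformly in $\eps$. Fatou's lemma and Lemma \ref{lem:P} give $\rho\in L^{p+1}$ and $P(\rho)\in L^{(p+1)/p}$. These exponents are dual. So the same computation for $\rho'-\rho$ passes to the limit and yields \eqref{H-1}.
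\end{proof}

\begin{theorem}\label{thm:hydro}
Let $d\le3$, let $\phi$ satisfy \textnormal{(R)} and \textnormal{(D)}, and let $\kappa,\bar\rho,T>0$. Start the Langevin dynamics from laws $\mu_0$ with $\Ent(\mu_0|\mu)\le CN$ under which $\pi_0$ converges in probability to a deterministic profile $\rho_0$. Then \eqref{pde} has exactly one weak solution $\rho\in\cD$ with initial value $\rho_0$, and $\pi\to\rho$ in probability in $\mathcal C$.
\end{theorem}

\begin{proof}
Apply Lemma \ref{lem:limit} with $u=0$. Uniqueness follows from \eqref{H-1}, since $P$ is nondecreasing.
\end{proof}

\section{Large deviations}\label{sec:ldp}

The precise form of \eqref{rate0} is $I=\infty$ outside $\cD$ and $I(\rho)=I_0(\rho_0)+J(\rho)$ on $\cD$, where
\[
I_0(\rho_0)=\int f(\rho_0)-f(\bar\rho),\qquad J(\rho)=\sup_H\Big(\cA_H(\rho)-\iint\rho|\nabla H|^2\Big).
\]
We begin with the standard estimate for the initial profile.

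\begin{lemma}\label{lem:static}
Let $\rho_0\in L^p(\T)$ be nonnegative with mass $\bar\rho$. As a weak neighbourhood $O$ shrinks to $\rho_0$, the upper and lower limits of $L^{-d}\log\mu(\pi_0\in O)$ both tend to $-I_0(\rho_0)$.
\end{lemma}

\begin{proof}
Divide $\T_L$ into $k^d$ equal cubes, and prescribe particle numbers in them whose densities converge to $\varrho_1,\dots,\varrho_{k^d}$. By Lemma \ref{lem:dyn}(i) we may restrict to $\Omega_K$ for upper bounds. There the bonds which leave a cube have energy at least $-C\sum(1+|w|)^{-a}$. This is $o(N)$ by H\"older's inequality and $\sum_zn_z^3\lesssim N$. For lower bounds confine the particles to the cubes shrunk by a factor $1-\delta$. Then those bonds have energy $O(N^2L^{-a})=o(N)$, and we let $\delta\to0$ afterwards.

By \eqref{free} the prescribed numbers thus have weight $\exp(-L^d(k^{-d}\sum_lf(\varrho_l)+o(1)))$ in $\frac1{N!}\int e^{-U}$. There are only polynomially many choices of numbers, so by convexity the total weight is $\exp(-L^d(f(\bar\rho)+o(1)))$. Let $k\to\infty$. The cube averages of $\rho_0$ converge in $L^p$, and the claim follows.
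\end{proof}

For the lower bound we cannot use the exact drift of a given path. It is only square integrable, and $P$ may be constant on intervals, so uniqueness for the driven equation is not available. Instead we use a smooth drift and correct it by a feedback.

\begin{lemma}\label{lem:feedback}
Let $\rho\in\cD$ satisfy $c_0\le\rho\le1/c_0$ for some $c_0>0$, and let $J(\rho)<\infty$. For every neighbourhood $O$ of $\rho$ and every $\delta'>0$ there is a feedback with the following property. Every weak solution $\rho'\in\cD$ of \eqref{forced} with flux $m'=2\rho'u[\rho']$ and $\rho'_0=\rho_0$ lies in $O$ and satisfies $\iint\rho'|u[\rho']|^2\le J(\rho)+\delta'$.
\end{lemma}

\begin{proof}
By the Riesz representation theorem $\rho$ solves \eqref{forced} with $m=2\rho u_0$, where $\iint\rho|u_0|^2=J(\rho)$. Choose a smooth field $u_1$ with $\iint|u_1-u_0|^2\le\delta^2$, and define
\[
u[\pi]=u_1-A\,\theta_\eps*\nabla(-\Delta)^{-1}(\pi_t-\rho_t).
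\]
We choose $\delta$ small, then $A\ge1$ large, then $\eps$ small. The symbols $O(\cdot)$ and $o(1)$ refer to $\eps\to0$ and are uniform in $\rho'$. Let $z=\rho'-\rho=-\Delta\psi$. The right side of \eqref{H-1} is
\begin{equation}\label{rhs}
2\int_0^t\!\!\int\big(zu_1+\rho(u_1-u_0)-A\rho'\,\theta_\eps*\nabla\psi\big)\cdot\nabla\psi .
\end{equation}

\emph{Step 1: a priori bounds.} With norms on $(0,T)\times\T$, the expression \eqref{rhs} is $O(1+\|z\|_{L^4}^3)$. By Lemma \ref{lem:P} and $p\ge3$, $z(P(\rho')-P(\rho))\ge cz^4-C$. Hence
\[
\|z\|_{L^4}=O(1),\qquad\|m'\|_{L^2}=O(1),\qquad\|\theta_\eps*\nabla\psi-\nabla\psi\|_{L^4}=O(\eps).
\]
Extend $P$ to an odd function. On functions of fixed mean, $-\Delta P(\cdot)$ is the subdifferential in $H^{-1}$ of the convex functional $\rho\mapsto\int\!\int_0^\rho P$. So for bounded initial data and $m'\in L^2$, equation \eqref{forced} has a solution in $L^{p+1}$ whose time derivative is in $L^2(0,T;H^{-1})$ and whose pressure is in $L^2(0,T;H^1)$, with norms controlled by the data \cite{Br71}. The proof of \eqref{H-1} does not use signs, so this solution is $\rho'$. Thus $\|\nabla P(\rho')\|_{L^2}=O(1)$.

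\emph{Step 2: $\rho'$ is rarely small.} Let
\[
G(r)=\int_r^\infty\big(P(c_0/2)-P(r')\big)_+dr',\qquad G^\sharp(r)=rG'(r)-G(r).
\]
Then $G\ge0$ is convex, $G^\sharp\le0$, and both vanish for $r\ge c_0/2$. Moreover $G'$ and $G^\sharp$ are Lipschitz functions of $P$. We have $\nabla G^\sharp(\rho')=\rho'\nabla G'(\rho')$, because $\nabla P(\rho')$ vanishes a.e.\ on the countably many level sets at which $P$ is not invertible. The chain rule \cite[Lemma 1.5]{AL83} allows us to test the equation with $G'(\rho')$. For a.e.\ $t$ this gives
\[
\int G(\rho'_t)\le2\int_0^t\!\!\int u[\rho']\cdot\nabla G^\sharp(\rho')=-2\int_0^t\!\!\int G^\sharp(\rho')(\dv u_1+Az)+O(\eps).
\]
Where $G^\sharp(\rho')\ne0$ we have $z\le-c_0/2$. So the right side is at most $O(\eps)$ if $Ac_0\ge2\|\dv u_1\|_\infty$. By Lemma \ref{lem:P} there is $c_1>0$, depending only on $c_0$ and $P$, with $G(c_1)>0$. Hence $\{\rho'<c_1\}$ has measure $O(\eps)$. With $E^2:=\iint\rho'|\nabla\psi|^2$ we obtain $\iint|\nabla\psi|^2\le E^2/c_1+o(1)$.

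\emph{Step 3: the feedback is cheap.} Integration by parts gives $|\int zu_1\cdot\nabla\psi|\le C\|\nabla u_1\|_\infty\int|\nabla\psi|^2$. By \eqref{H-1}, \eqref{rhs} and Step 2,
\[
\max\Big(\tfrac12\sup_t\|\nabla\psi_t\|_2^2,\ 2AE^2\Big)\le C_{u_1}E^2+C\delta E+o(1).
\]
Here $C_{u_1}$ is independent of $A$, and $C$ is independent of $A$, $u_1$ and $\delta$. For $A\ge C_{u_1}$ it follows that $AE\le C\delta+o(1)$ and $\sup_t\|\nabla\psi_t\|_2^2\le C\delta^2/A+o(1)$. So for $A$ large and $\eps$ small, $\rho'\in O$ and $|\iint z|u_1|^2|\le\delta^2$. Then
\[
\Big(\iint\rho'|u[\rho']|^2\Big)^{1/2}\le\Big(\iint\rho'|u_1|^2\Big)^{1/2}+AE+o(1)\le J(\rho)^{1/2}+C\delta .\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:ldp}
Let $d\le3$, let $\phi$ satisfy \textnormal{(R)} and \textnormal{(D)}, and let $\kappa,\bar\rho,T>0$. Let $\cD_b$ be the set of paths in $\cD$ which are bounded away from $0$ and $\infty$. For all closed $\mathcal F\subset\mathcal C$ and open $\mathcal O\subset\mathcal C$,
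\[
\limsup_{L\to\infty}L^{-d}\log\PP(\pi\in\mathcal F)\le-\inf_{\mathcal F}I,\qquad
\liminf_{L\to\infty}L^{-d}\log\PP(\pi\in\mathcal O)\ge-\inf_{\mathcal O\cap\cD_b}I .
\]
\end{theorem}

\begin{proof}
By Lemma \ref{lem:mart}(i) it suffices to prove the upper bound for small neighbourhoods of each $\rho\in\mathcal C$. If $\rho\notin\cD$, then either its mass differs from $\bar\rho$ at some time, or $\sup_{t,\eps}\|\theta_\eps*\rho_t\|_p=\infty$. The first case is trivial and the second is covered by Lemma \ref{lem:mart}(ii).

Let $\rho\in\cD$ and fix $H$ and $\delta>0$. Choose $\eps$ so small that $|\cA_H^\eps(\rho)-\cA_H(\rho)|<\delta$ and that the upper limit in Lemma \ref{lem:mart}(iii) is below $-1/\delta$. Let $O$ be a small neighbourhood of $\rho$. On $\{\pi\in O\}$, outside the exceptional event of that lemma,
\[
\mathcal M^{\nabla H}-L^d\int_0^T\pi_t(|\nabla H|^2)\,dt\ge L^d\Big(\cA_H(\rho)-\iint\rho|\nabla H|^2-3\delta\Big).
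\]
The exponential of the left side has conditional mean one given the initial state. With Lemma \ref{lem:static} we get, for $O$ small enough,
\[
\limsup_{L\to\infty}L^{-d}\log\PP(\pi\in O)\le-\min\Big(\frac1\delta,\ I_0(\rho_0)+\cA_H(\rho)-\iint\rho|\nabla H|^2-4\delta\Big).
\]
As $H$ and $\delta$ are arbitrary, the upper bound follows.

Now let $\rho\in\mathcal O\cap\cD_b$ with $I(\rho)<\infty$. By Lemma \ref{lem:static} there are neighbourhoods $O_L$, shrinking slowly to $\rho_0$, such that $\mu_0=\mu(\,\cdot\mid\pi_0\in O_L)$ satisfies $\Ent(\mu_0|\mu)\le L^d(I_0(\rho_0)+o(1))$. Let $\QQ$ be as in Lemma \ref{lem:limit}, with the feedback of Lemma \ref{lem:feedback}. These lemmas and \eqref{girsanov} give $\QQ(\pi\in\mathcal O)\to1$ and $\limsup L^{-d}\Ent(\QQ|\PP)\le I(\rho)+\delta'$. Apply \eqref{entineq} and let $\delta'\to0$.
\end{proof}

\begin{remark}\label{rem:open}
\begin{enumerate}
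\item We do not prove the lower bound at paths which are unbounded or approach vacuum. This is an approximation problem for \eqref{forced} alone. For the zero range process the corresponding problem is solved in \cite{FG23}.
\item The essential use of $d\le3$ is in Lemma \ref{lem:short}. In higher dimensions $L^{d-2}$ particles suffice for a compressed chain across the torus, and our argument does not exclude such chains.
\item The local equilibrium estimates give no rate of convergence. In particular they do not give Gaussian equilibrium fluctuations for singular potentials.
\end{enumerate}
\end{remark}

\end{document}
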